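\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tp}{top}

\title{Maximal numbers of geometric permutations of convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A line that meets $n$ pairwise disjoint convex sets visits them in some
order, called a geometric permutation. In the plane, a family has at
most $2n-2$ such permutations~\cite{ES}. In dimension $d\geq3$, the
maximum had only been located between $\Omega(n^{d-1})$ and
$O(n^{2d-3}\log n)$.

We show that the maximum is $\Theta(n^{2d-3})$ in every dimension. In
particular, it is cubic in dimension three. For the upper bound, we use
the western-most corners introduced for counting faces of Minkowski
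sums. We treat these witnesses as generators of a vector space, and
show that they can be exchanged until only a constant number remain,
on average, for each choice of $2d-3$ sets. The matching lower bound
comes from polygons inscribed in a saddle surface.
\end{abstract}

\section{Introduction}

A \emph{line transversal} of a family of pairwise disjoint convex sets
$K_1,\ldots,K_n$ in $\R^d$ is a line that meets all of them. It meets
the sets in a definite order, up to reversal, and this order is called
a \emph{geometric permutation} of the family~\cite{KLZ}. Transversals
with different permutations lie in different connected components of
the space of transversals, and the number of permutations is one of the
basic quantities of geometric transversal theory~\cite{HW}. We write
$g_d(n)$ for its maximum over all families of $n$ sets in $\R^d$.

A simple bound is due to Wenger~\cite{Wenger}. Separate each pair of
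sets by a hyperplane. The order in which a transversal meets two sets
depends only on the sense in which it crosses their hyperplane. The
permutation is therefore determined by the cell that contains the
direction of the line, in an arrangement of $\binom n2$ great spheres
on $S^{d-1}$. This gives $g_d(n)=O(n^{2d-2})$.

In the plane, the exact answer is $g_2(n)=2n-2$ for
$n\geq4$~\cite{KLZ,ES}. For $d\geq3$, Katchalski, Lewis and
Liu~\cite{KLL} constructed families with $\Omega(n^{d-1})$
permutations. This is the right order for balls~\cite{SMS}, for fat
sets~\cite{KV}, and for transversals through a fixed point~\cite{AS},
which made $n^{d-1}$ the natural guess in general. Wenger's bound stood
for twenty years, until Rubin, Kaplan and Sharir~\cite{RKS} lowered it
to $O(n^{2d-3}\log n)$. These are the best general bounds known to us.

Our starting point is a method for a different problem. To count the
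faces of a Minkowski sum of many polytopes, Weibel~\cite{Weibel},
extending a three-dimensional argument of~\cite{FHW}, gives each cell
of the Gaussian map a witness, its \emph{western-most corner}. A
witness is determined by at most $d-1$ summands, and it is present in
every partial sum that includes these summands. The whole sum can thus
be understood by looking at a few summands at a time.

Wenger's arrangement is the Gaussian map of a sum of segments, one for
each pair of sets. A witness then involves up to $2d-2$ sets, and the
question is how many of the witnesses are really needed. Our main
result answers it up to a constant factor.

\begin{thm}\label{thm:main}
For any $d\geq3$ and $n\geq2$,
\[
\left\lfloor\frac{n}{2d-3}\right\rfloor^{2d-3}\;\leq\;g_d(n)\;\leq\;
\frac{5}{2^{d-2}}\,n^{2d-3}.
\]
The lower bound holds even for families of polytopes.
\end{thm}

The idea of the upper bound is to replace each witness by a function on
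the set of permutations. These functions span a space whose dimension
is the number we want. A witness that involves $2d-2$ sets determines a
line, the intersection of its $d-1$ separating hyperplanes. If some
other set misses that line, we obtain a linear relation, which
expresses the witness through others that involve the new set. We apply
such relations until few witnesses are left. Together with the planar
result, the theorem gives:

\begin{cor}\label{cor}
For every fixed $d\geq2$, we have $g_d(n)=\Theta(n^{2d-3})$. In
particular, $g_3(n)=\Theta(n^3)$, and $g_d(n)$ is not in $O(n^{d-1})$
for any $d\geq3$.
\end{cor}

Several ingredients come from earlier work. The linear form of the
witness argument (Lemma~\ref{lem:corner}) is a case of a theorem of
Varchenko and Gelfand~\cite{VG}. The idea of testing the other sets
against the common line of $d-1$ separating hyperplanes, and then
passing to a planar section, is from~\cite{RKS}. Our planar estimate is
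in the spirit of~\cite{ES}, and the averaging step is a form of
backwards analysis~\cite{Seidel}. Convex sets inscribed in a hyperbolic
paraboloid were used by Cheong, Goaoc and Holmsen~\cite{CGH} for other
questions on transversals. What we add is the exchange relation, the
order in which it is applied, and the construction of
Section~\ref{sec:max}.

Section~\ref{sec:perm} sets up the notation. Section~\ref{sec:3d}
describes the upper bound informally in dimension three, and
Section~\ref{sec:high} proves it in all dimensions. We construct
families with many permutations in Section~\ref{sec:max}, and conclude
in Section~\ref{sec:sum}. Two counting lemmas are proved in the
appendix.

\section{Geometric permutations}\label{sec:perm}

Let $K_1,\ldots,K_n$ be pairwise disjoint convex sets in $\R^d$, with
$d\geq3$ and at least one transversal. We choose one transversal for
each geometric permutation, and on each chosen line one point of each
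set. Replacing $K_a$ by the convex hull of its chosen points keeps the
sets disjoint and preserves these permutations. We may therefore assume
that all sets are polytopes.

We choose coordinates so that each chosen line has a direction vector
$(w,1)$ with $w\in\R^{d-1}$, and orient the line by this vector. Let
$W\subset\R^{d-1}$ be the set of these points $w$.

For each pair $p=\{a,b\}$ of indices, we fix an affine function
$\sigma_{ab}=-\sigma_{ba}$ on $\R^d$ that is negative on $K_a$ and
positive on $K_b$. Its zero set is the \emph{separating hyperplane}
$h_p$. The points $w$ for which $(w,1)$ is parallel to $h_p$ form a set
$H_p\subset\R^{d-1}$. Since the sets are compact, the functions
$\sigma_{ab}$ can be perturbed. We may thus assume that the $H_p$ are
hyperplanes forming a \emph{simple} arrangement: any $j\leq d-1$ of
them meet in a flat of dimension $d-1-j$, and no $d$ of them have a
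common point. In particular, any $d-1$ of the hyperplanes $h_p$ have
linearly independent normals.

This arrangement is the central projection of one hemisphere of the
Gaussian map of a Minkowski sum, the sum of segments normal to the
$h_p$. Its subarrangements correspond to the partial sums. By a
\emph{cell} we always mean an open cell of full dimension.

For $w\notin H_{\{a,b\}}$, let $\chi_{ab}(w)=1$ if $\sigma_{ab}$
increases in direction $(w,1)$, and $\chi_{ab}(w)=0$ otherwise. Thus
$\chi_{ba}=1-\chi_{ab}$. For each pair $p$, we fix one of these two
functions and call it $\chi_p$.

\begin{lemma}\label{lem:order}
Let $\ell$ be a chosen line, with direction $(w,1)$. Then $w$ is on no
$H_p$, and $\ell$ meets $K_a$ before $K_b$ if and only if
$\chi_{ab}(w)=1$. If $K_b$ lies between $K_a$ and $K_e$ along $\ell$,
then $\sigma_{ab}>0$ on $\ell\cap K_e$.
\end{lemma}
\begin{proof}
The restriction of $\sigma_{ab}$ to $\ell$ is affine, negative on
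$\ell\cap K_a$ and positive on $\ell\cap K_b$. So it is strictly
increasing in the sense that leads from $K_a$ to $K_b$. All three
statements follow.
\end{proof}

Consequently, the directions of different chosen lines lie in different
cells. The number of geometric permutations is $|W|$, the dimension of
the space $\R^W$ of real functions on $W$.

To a set $T$ of at most $d-1$ pairs we associate the \emph{monomial}
\[
\mu_T=\prod_{p\in T}\chi_p,\qquad \mu_\emptyset=1.
\]
The \emph{support} of $T$ is the set of indices that occur in its
pairs. We call $T$, and its monomial, \emph{small} if the support has
at most $2d-3$ elements. Otherwise $T$ consists of exactly $d-1$
disjoint pairs, and we call it a \emph{matching}.

\section{Transversals in dimension 3}\label{sec:3d}

This section is an informal preview. Nothing in it is needed for the
proofs.

For $d=3$, the $H_p$ are lines in a plane, and we call some generic
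direction of that plane west. Apart from $O(n^2)$ cells that are
unbounded to the west, each cell has a western-most corner, which is
the crossing of two lines $H_p$ and $H_q$. The indicator function of
the cell is that of the quadrant at this corner, corrected by quadrants
at corners further east. So the monomials of degree at most two span
$\R^W$. If $p$ and $q$ share an index, the corner involves three sets,
and there are only $O(n^3)$ such corners. The difficulty comes from
disjoint pairs, of which there are on the order of $n^4$.

Let $p=\{x,y\}$ and $q=\{a,b\}$ be disjoint. The planes $h_p$ and $h_q$
cut space into four wedges around a line. Suppose that a fifth set
$K_e$ misses this line. By convexity it misses one of the wedges, say
the one on the side of $K_y$ and of $K_b$. Then no transversal has both
$y$ between $x$ and $e$, and $b$ between $a$ and $e$. Hence a certain
function on a partial arrangement of four lines vanishes on $W$. We
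expand this function over the corners of the partial arrangement, which
are also corners of the whole arrangement. The result expresses
$\chi_{xy}\chi_{ab}$ through $\chi_{ey}\chi_{ab}$, $\chi_{xy}\chi_{eb}$
and small monomials.

Now rank the sets, and let $y$ be the first of the four indices. Let
$B$ be the set of indices that come before $x$, $a$ and $b$. If some
$e\in B\setminus\{y\}$ can be exchanged for one of these three, we make
the exchange, and the second index of the witness becomes earlier.
Otherwise we look at the sections of $K_x$ and of the sets of $B$ by
the plane $h_q$. Provided that none is empty, the section of $K_x$ is
extreme in some direction, and we can exchange $y$ for the section that
is extreme in the opposite direction. A planar family has only linearly
many such extreme pairs. For a random ranking, $x$ therefore has $O(1)$
partners on average, and $O(1)$ witnesses remain for each triple
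$x,a,b$.

It matters that $B$ is cut off at the second index rather than at the
first. In this way $B$ does not depend on $y$, and all candidates for
$y$ are compared within a single planar family. Cutting at the first
index would lead to a growing sequence of families, and to a harmonic
sum.

\section{Extension to higher dimensions}\label{sec:high}

We now prove the upper bound of Theorem~\ref{thm:main}. There are three
steps. We first use western-most corners to expand functions in
monomials, in any partial arrangement. We then derive the exchange
relation. Finally, we use it to find a short list of monomials that
spans $\R^W$.

In~\cite{Weibel}, west is a rotation around a subspace of codimension
two. We place this subspace on the boundary of our hemisphere. The
meridians then project to parallel hyperplanes, and going west means
decreasing a linear function. In the next lemma, $\chi_p$ is the
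indicator function of one side of $H_p$, and $\mu_T$ is defined as
above.

\begin{lemma}\label{lem:corner}
Let $(H_p)_{p\in I}$ be a simple arrangement in $\R^D$, $D\geq1$. Every
function $f$ on its cells can be written as
\[
f=\sum_{T\subseteq I,\ |T|\leq D}c_T\,\mu_T .
\]
Suppose that $|T|=D$, and that near the vertex $\bigcap_{p\in T}H_p$
the function $f$ is the indicator of one of the $2^D$ orthants at that
vertex. Then $c_T=\pm1$.
\end{lemma}
\begin{proof}
The indicator of a cell is a product of $|I|$ factors $\chi_p$ or
$1-\chi_p$. This gives the expansion if $|I|\leq D$, so let $|I|>D$.
Choose a linear function $\theta$ that is not constant on any flat of
positive dimension of the arrangement. Let $U$ be a level hyperplane of
$\theta$ that lies strictly to the west of all vertices.

The arrangement induced on $U$ is simple. By induction on $D$, some
combination of monomials of degree at most $D-1$ agrees with $f$ on all
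cells that meet $U$. (If $D=1$, then $U$ is a point and a constant will
do.) It remains to expand the indicator of a cell $C$ that does not
meet $U$.

The closure of $C$ has a vertex, so $C$ lies to the east of $U$. Hence
$\theta$ attains its minimum on the closure. It does so at a single
vertex $v$, because it is constant on no edge. This vertex is the
western-most corner of $C$. Let $O$ be the cell containing $C$ in the
partial arrangement of the $D$ hyperplanes through $v$. The orthant $O$
coincides with $C$ near $v$, so $v$ is also the unique western-most
point of the closure of $O$. Any other cell contained in $O$ is not
incident to $v$. Such a cell therefore misses $U$, and has its corner
strictly to the east of $v$. The indicator of $O$ is a product of $D$
factors $\chi_p$ or $1-\chi_p$. Subtracting from it the indicators of
the other cells in $O$, and treating the cells from east to west, we
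obtain the required expansion for $C$.

For the last statement, note that near the vertex the functions
$\chi_p$ with $p\in T$ take all $2^D$ combinations of values, and the
others are constant. The expansion then becomes an identity between
multilinear polynomials in these $D$ variables. The coefficient of
their product is $\pm1$ on the left. It is $c_T$ on the right, because
no other set in the sum contains $T$.
\end{proof}

Taking $D=d-1$ and the whole arrangement, we see that the small
monomials and the monomials of matchings together span $\R^W$. We next
apply the same lemma to a partial arrangement.

If $N$ is a set of $d-2$ disjoint pairs, then
$\Pi(N)=\bigcap_{p\in N}h_p$ is a two-dimensional plane in $\R^d$. For
a further pair $\{x,y\}$, the hyperplane $h_{\{x,y\}}$ cuts this plane
into two closed half-planes
\[
\Pi_x=\Pi(N)\cap\{\sigma_{xy}\leq0\},\qquad
\Pi_y=\Pi(N)\cap\{\sigma_{xy}\geq0\}.
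\]

\begin{lemma}\label{lem:exchange}
Let $M=N\cup\{\{x,y\}\}$ be a matching, and let $e$ be an index outside
its support such that $K_e\cap\Pi_y=\emptyset$. Then on $W$, the
function $\mu_M$ is a linear combination of small monomials and of
monomials $\mu_{M'}$, where $M'$ is obtained from $M$ by replacing one
index other than $y$ with $e$.
\end{lemma}
\begin{proof}
Write the pairs of $M$ as $\{x_i,y_i\}$, $i=1,\ldots,d-1$, with $x_1=x$
and $y_1=y$. The image of $K_e$ under the affine map
$(\sigma_{x_1y_1},\ldots,\sigma_{x_{d-1}y_{d-1}})$ is compact and
convex. By hypothesis, it is disjoint from the closed ray
$\{(r,0,\ldots,0):r\geq0\}$. So some linear form is negative on the
image and nonnegative on the ray. In other words, there are numbers
$\alpha_i$, with $\alpha_1\geq0$, such that
$\sum_i\alpha_i\sigma_{x_iy_i}<0$ on $K_e$. For $i\geq2$, we swap the
names $x_i$ and $y_i$ if $\alpha_i<0$. All coefficients are then
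nonnegative, so no point of $K_e$ has $\sigma_{x_iy_i}>0$ for every
$i$. By Lemma~\ref{lem:order},
\begin{equation}\label{eq:forbid}
\text{no chosen line has $K_{y_i}$ between $K_{x_i}$ and $K_e$ for
every $i$.}
\end{equation}

Let $v$ be the vertex $\bigcap_{p\in M}H_p$. Since the arrangement is
simple, $v$ lies on none of the hyperplanes $H_{\{y_i,e\}}$. Define
\[
f_i=\begin{cases}
\chi_{x_iy_i}\,\chi_{y_ie}&\text{if }\chi_{y_ie}(v)=1,\\
\chi_{y_ix_i}\,\chi_{ey_i}&\text{if }\chi_{y_ie}(v)=0,
\end{cases}
\qquad\qquad f=f_1\cdots f_{d-1}.
\]
In both cases, if $f_i=1$ at the direction of a chosen line, then
$K_{y_i}$ lies between $K_{x_i}$ and $K_e$ on that line.
By~\eqref{eq:forbid}, $f$ vanishes on $W$. On the other hand, the
second factor of each $f_i$ equals $1$ near $v$, so near $v$ the
function $f$ is the indicator of one orthant.

We expand $f$ by Lemma~\ref{lem:corner}, in the partial arrangement of
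the $2d-2$ pairs $\{x_i,y_i\}$ and $\{y_i,e\}$. The coefficient of
$\mu_M$ is $\pm1$. A matching formed from these pairs uses each $y_i$
exactly once, and $e$ at most once. So it is either $M$, or $M$ with
one $x_i$ replaced by $e$. All other monomials of the expansion are
small. We restrict the expansion to $W$ and solve for $\mu_M$.
\end{proof}

The lemma also holds with the roles of $x$ and $y$ reversed, and we
will use it in both forms. To describe where the exchanges stop, we
need a fact about the plane.

Consider finitely many nonempty, pairwise disjoint, compact convex sets
$C_a$ in a plane. For a unit vector $\nu$, let
$\varphi_a(\nu)=\min_{z\in C_a}\langle\nu,z\rangle$. We call $\nu$
\emph{generic} if the numbers $\varphi_a(\nu)$ are distinct and the
numbers $\varphi_a(-\nu)$ are distinct. For generic $\nu$, let
$\tp(\nu)$ be the index that maximizes $\varphi_a(\nu)$. A pair of
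distinct indices is \emph{extreme} if it equals
$\{\tp(\nu),\tp(-\nu)\}$ for some generic $\nu$.

\begin{lemma}\label{lem:plane}
All but finitely many unit vectors are generic, and a family of $m$
sets has at most $2m$ extreme pairs.
\end{lemma}

The proof is in Appendix~\ref{app:plane}.

Let $N$ be a set of $d-2$ disjoint pairs, and let $S$ be a nonempty set
of indices outside its support. We define a graph $\Gamma(N,S)$ on $S$
as follows.
\begin{itemize}
\item If every $K_a$ with $a\in S$ meets $\Pi(N)$, the edges are the
extreme pairs of the family of sections $K_a\cap\Pi(N)$, $a\in S$.
\item Otherwise, the edges are the pairs that contain every index
$a\in S$ for which $K_a$ misses $\Pi(N)$.
\end{itemize}
In the first case we apply Lemma~\ref{lem:plane}, and in the second
case all edges share an endpoint. So in both cases,
\begin{equation}\label{eq:sparse}
\Gamma(N,S)\text{ has at most }2|S|\text{ edges.}
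\end{equation}

We now fix a linear order on the indices, which we call the
\emph{ranking}. The graphs $\Gamma(N,S)$ do not depend on it. A
\emph{frame} $(N,x)$ consists of a set $N$ of $d-2$ disjoint pairs and
an index $x$ outside its support, so it involves $2d-3$ indices. Let
$B(N,x)$ be the set of indices that come before all of these. The
matchings \emph{retained} by the frame are
\[
N\cup\{\{x,y\}\},\qquad\text{where $y$ is a neighbor of $x$ in }
\Gamma\bigl(N,\,B(N,x)\cup\{x\}\bigr).
\]
The following lemma is the main step of the proof.

\begin{lemma}\label{lem:span}
For any ranking, $\R^W$ is spanned by the small monomials and the
monomials of retained matchings.
\end{lemma}
\begin{proof}
Let $V$ be their span. It is enough to show that $\mu_M\in V$ for every
matching $M$. We define the \emph{level} of $M$ as the rank of the
second earliest index of its support, and use induction on the level.

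Let $y$ be the earliest index of $M$, let $x$ be its partner, and let
$N$ be the set of the other pairs. Put $B=B(N,x)$, $S=B\cup\{x\}$ and
$\Pi=\Pi(N)$. Then $y$ is the only index of $M$ in $B$, and the level
of $M$ is $|B|+1$. Any matching with two indices in $B$ has a lower
level, so its monomial is in $V$ by induction. We distinguish three
cases.

\emph{Case 1: $K_e$ misses $\Pi_y$ for some $e\in B\setminus\{y\}$.}
We apply Lemma~\ref{lem:exchange}. Each matching $M'$ that appears
contains both $y$ and $e$, so $\mu_{M'}\in V$. Hence $\mu_M\in V$.

In the other two cases, $K_e$ meets $\Pi_y$ for every
$e\in B\setminus\{y\}$.

\emph{Case 2: $K_x$ or $K_y$ misses $\Pi$.} The pair $\{x,y\}$ then
contains every index of $S$ whose set misses $\Pi$. So it is an edge of
$\Gamma(N,S)$, and $M$ is retained.

\emph{Case 3: $K_x$ and $K_y$ both meet $\Pi$.} Now all sections
$C_a=K_a\cap\Pi$, $a\in S$, are nonempty. Choose an origin in $\Pi$ on
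the line $\Pi_x\cap\Pi_y$, and let $\nu$ be the unit normal of this
line that points into $\Pi_x$. Since $\sigma_{xy}$ strictly separates
$K_x$ from $K_y$, and every set of $B$ meets $\Pi_y$, we have
\[
\varphi_x(\nu)>0,\qquad \varphi_y(-\nu)>0,\qquad
\varphi_e(\nu)\leq0\quad\text{for all }e\in B.
\]
Take a generic $\nu'$ close to $\nu$, and let $b=\tp(-\nu')$. By
continuity, if $\nu'$ is close enough, then $\tp(\nu')=x$ and $b$
maximizes $\varphi_a(-\nu)$ over $a\in S$. In particular
$\varphi_b(-\nu)>0$, which means that $K_b$ misses $\Pi_x$. Thus
$b\neq x$, the pair $\{x,b\}$ is extreme, and $N\cup\{\{x,b\}\}$ is
retained.

If $b=y$, we are done. Otherwise we apply Lemma~\ref{lem:exchange} with
$e=b$ and with the roles of $x$ and $y$ reversed. Each matching that
appears is obtained by replacing an index other than $x$ with $b$. If
the replaced index is $y$, we get the retained matching above. If it is
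an index of $N$, the new matching contains both $y$ and $b$, which are
in $B$. All these monomials are in $V$, and so is $\mu_M$.
\end{proof}

It remains to choose a ranking that retains few matchings.

\begin{lemma}\label{lem:average}
Let $N$ be a set of $d-2$ disjoint pairs. For a uniformly random
ranking, the expected total number of matchings retained by the frames
$(N,x)$, over all $x$, is at most $4(n-2d+4)$.
\end{lemma}

The proof is in Appendix~\ref{app:average}.

We can now count. Put $P=n^2/2$, so that $1+\binom n2\leq P$. There are
at most $P^{d-2}$ sets of at most $d-2$ pairs. A small set of $d-1$
pairs contains two pairs with a common index, so there are at most
$3\binom n3P^{d-3}\leq nP^{d-2}$ of these. By Lemma~\ref{lem:average}
and $d\geq3$, some ranking retains at most $4(n-2)P^{d-2}$ matchings.
For this ranking, Lemma~\ref{lem:span} gives
\[
|W|=\dim\R^W\leq\bigl(1+n+4(n-2)\bigr)P^{d-2}\leq
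\frac{5}{2^{d-2}}\,n^{2d-3}.
\]
This proves the upper bound of Theorem~\ref{thm:main}.

\section{Maximum number of permutations}\label{sec:max}

We now prove the lower bound. A direction has $d-1$ degrees of freedom.
We obtain a factor of order $n^2$ from each of the first $d-2$, and a
factor of order $n$ from the last one. The quadratic factors come from
the following family in $\R^3$, with coordinates $(s,\xi,\zeta)$. Lines
are oriented by increasing $s$ throughout this section.

\begin{lemma}\label{lem:saddle}
For any $k\geq2$, there are numbers $R>1$ and $0<\eta<1$, a set $Q$ of
$k^2$ positive numbers, a family $\mathcal A$ of $2k$ pairwise disjoint
convex sets in the slab $1\leq s\leq R$, and distinct orders $\pi_t$ of
$\mathcal A$ for $t\in Q$, with the following property. For $t\in Q$
and $|\alpha|,|\beta|\leq\eta$, the line
\[
s\mapsto(s,\;ts+\alpha,\;t+\beta s)
\]
meets all sets of $\mathcal A$, in the order $\pi_t$. Moreover, there
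are two sets that have the same relative order in all the $\pi_t$.
\end{lemma}
\begin{proof}
For $1\leq i,j\leq k$, let $a_i=k^2+i$ and $b_j=k^2+k(j+1)$. The
differences $b_j-a_i$ take each of the values $k,\ldots,k^2+k-1$
exactly once. Let $Q$ be the set of numbers $t$ with
$2t=k+m-\frac12$, for $m=1,\ldots,k^2$. The lines $L_t(s)=(s,ts,t)$ lie
on the saddle $\xi=s\zeta$. Define the polygons
\[
A_i^+=\conv\{L_t(a_i+t):t\in Q\},\qquad
A_j^-=\conv\{L_t(b_j-t):t\in Q\}.
\]
The $A_i^+$ lie in the distinct parallel planes $s=a_i+\zeta$, and the
$A_j^-$ lie in the distinct parallel planes $s=b_j-\zeta$. At a point
of $A_i^+$ given by convex coefficients $\lambda_t$, we have
\[
\xi-s\zeta=\sum_t\lambda_tt^2-\Bigl(\sum_t\lambda_tt\Bigr)^2\geq0,
\]
with equality only if a single coefficient is nonzero. On $A_j^-$, the
same formula holds for $s\zeta-\xi$. A common point of $A_i^+$ and
$A_j^-$ would therefore have $\zeta=t\in Q$ and $a_i+t=b_j-t$. This is
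impossible, because $2t$ is not an integer. So the $2k$ polygons are
pairwise disjoint.

The line $L_t$ meets all the polygons. Let $\pi_t$ be the order in
which it does so. It meets $A_j^-$ before $A_i^+$ exactly when
$b_j-a_i<2t$. For $2t=k+m-\frac12$, this happens for exactly $m$ pairs
$(i,j)$, so the orders are distinct. In all of them, $A_1^+$ comes
before $A_2^+$.

The polygons lie in a slab $2\leq s\leq R-1$ for some $R$. Let
$\mathcal A$ consist of their closed $\varepsilon$-neighborhoods, where
$0<\varepsilon<1$ is small enough to keep them disjoint. Put
$\eta=\varepsilon/(R+1)$. For $1\leq s\leq R$, the point of the
perturbed line is within distance $\varepsilon$ of $L_t(s)$. So that
line meets the sets of $\mathcal A$ at the parameters $a_i+t$ and
$b_j-t$, and hence in the order $\pi_t$.
\end{proof}

Let $k=\lfloor n/(2d-3)\rfloor$. The bound is trivial for $k\leq1$, so
assume that $k\geq2$, and take $R$, $\eta$, $Q$ and $\mathcal A$ from
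the lemma. With $\tau=\max Q$, we choose constants
\[
Y=\frac\tau\eta,\qquad X>\max\Bigl(R,\frac{\tau Y}\eta\Bigr),\qquad
\delta=\frac{\eta}{(k+1)X^{d-2}},\qquad Z=\tau+R.
\]
We use coordinates $(s,z_1,\ldots,z_{d-1})$ in $\R^d$. For any
$t_1,\ldots,t_{d-2}\in Q$ and $m\in\{0,\ldots,k\}$, and with $t_0=0$,
consider the line
\begin{equation}\label{eq:lines}
z_j=t_{j-1}+\frac{Yt_j}{X^j}\,s\quad(1\leq j\leq d-2),\qquad
z_{d-1}=t_{d-2}+\bigl(m+\tfrac12\bigr)\delta s.
\end{equation}
We construct a family that is met by all these lines, in an order from
which the parameters can be read.

We first place $d-2$ copies of $\mathcal A$ at different scales. For
$1\leq j\leq d-2$, let
\[
\psi_j(s,z_1,\ldots,z_{d-1})=(s/X^j,\;z_j/Y,\;z_{j+1}).
\]
The $j$th \emph{block} consists of the $2k$ convex sets
$\psi_j^{-1}(A)\cap\{z_{d-1}\leq Z\}$, for $A\in\mathcal A$. They are
pairwise disjoint and lie in the slab $X^j\leq s\leq RX^j$. Since
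$X>R$, different blocks are disjoint too.

The image under $\psi_j$ of the line~\eqref{eq:lines} is a line of the
form given in Lemma~\ref{lem:saddle}, with
\[
t=t_j,\qquad\alpha=\frac{t_{j-1}}Y,\qquad
\beta=\begin{cases}
Yt_{j+1}/X&\text{if }j<d-2,\\
(m+\frac12)\delta X^{d-2}&\text{if }j=d-2.
\end{cases}
\]
Our constants ensure that $0\leq\alpha,\beta\leq\eta$. Also, for
$0\leq s\leq RX^{d-2}$, the line~\eqref{eq:lines} satisfies
$z_{d-1}\leq\tau+\eta R\leq Z$. It therefore meets all sets of the
$j$th block, in the order $\pi_{t_j}$.

We then add $k$ sets that detect $m$. For $1\leq i\leq k$, let
$c_i=(2k+2)^iZ$ and
\[
E_i=\bigl\{(s,z_1,\ldots,z_{d-1}):\ z_{d-1}=c_i+i\delta s,\ \
|s|\leq2c_i/\delta\bigr\}.
\]
These sets are convex. They miss the blocks, because $z_{d-1}>Z$ at
every point of $E_i$ with $s>0$. They are also pairwise disjoint.
Indeed, a common point of $E_i$ and $E_{i'}$, with $i<i'$, would give
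$c_{i'}-c_i=(i-i')\delta s\leq2kc_i$, whereas
$c_{i'}-c_i\geq(2k+1)c_i$.

The line~\eqref{eq:lines} crosses the hyperplane of $E_i$ at
\[
s=\frac{c_i-t_{d-2}}{(m+\frac12-i)\,\delta}.
\]
The numerator lies between $R$ and $c_i$, and
$\frac12\leq|m+\frac12-i|\leq k$. So $|s|\leq2c_i/\delta$, and the line
meets $E_i$. If $i>m$, then $s<0$, and $E_i$ comes before all blocks.
If $i\leq m$, then $s\geq R/(k\delta)>RX^{d-2}$, and $E_i$ comes after
all blocks.

So far we have used $2k(d-2)+k=(2d-3)k$ sets. We complete the family to
$n$ sets with distinct hyperplanes $\{s=c\}$, where $c>2c_k/\delta$.
These miss the other sets and meet all the lines.

The order along the line~\eqref{eq:lines} determines each $t_j$,
through the $j$th block. It determines $m$, as the number of sets $E_i$
that follow the blocks. No two of these orders are reverses of each
other, by the last statement of Lemma~\ref{lem:saddle}. The family thus
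has at least
\[
(k^2)^{d-2}(k+1)\geq k^{2d-3}
\]
geometric permutations. Its sets can be replaced by polytopes, as at
the beginning of Section~\ref{sec:perm}. This completes the proof of
Theorem~\ref{thm:main}.

\section{Summary}\label{sec:sum}

The maximum number of geometric permutations of $n$ disjoint convex
sets in $\R^d$ is of order $n^{2d-3}$. Counting western-most corners in
the arrangement of directions only gives $O(n^{2d-2})$. But a corner
can be examined in any partial arrangement that contains it, and the
relations found there remove one factor of $n$. The construction shows
that nothing more can be removed.

We have not tried to optimize the constants. Our polytopes also have a
number of vertices that grows with $n$, and we do not know whether sets
of bounded complexity can have as many permutations.

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:plane}}\label{app:plane}

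We use the basic bound on Davenport--Schinzel sequences of order
two~\cite[Chapter~1]{SA}: a sequence on $m$ symbols, with no two equal
consecutive terms and no subsequence $a,b,a,b$ with $a\neq b$, has
length at most $2m-1$.

\paragraph{Lemma~\ref{lem:plane}}
{\em All but finitely many unit vectors are generic, and a family of
$m$ sets has at most $2m$ extreme pairs.}

\begin{proof}
We claim that for $a\neq b$, the continuous function
$\varphi_a-\varphi_b$ has at most two zeros on the unit circle. This
function does not depend on the origin, and it extends to all vectors
by positive homogeneity. Choose orthonormal coordinates in which the
first coordinate is negative on $C_a$ and positive on $C_b$. For either
choice of sign, $\varphi_a(r,\pm1)$ is strictly decreasing in $r$, and
$\varphi_b(r,\pm1)$ is strictly increasing. So there is at most one
zero on each of the two open half-circles. There is none at
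$(\pm1,0)$. This proves the claim, and the first statement follows.

Starting at a generic vector, let $\nu$ turn once around the circle,
and list the successive values of $\tp(\nu)$ without immediate
repetitions. A subsequence $a,b,a,b$ would give three zeros of
$\varphi_a-\varphi_b$. So the list has at most $2m-1$ terms, and $\tp$
changes at no more than $2m-2$ points. The set
$\{\tp(\nu),\tp(-\nu)\}$ depends only on the line spanned by $\nu$. As
this line turns, the set can change only when the line contains one of
those points. It therefore takes at most $\max(1,2m-2)$ values.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:average}}\label{app:average}

\paragraph{Lemma~\ref{lem:average}}
{\em Let $N$ be a set of $d-2$ disjoint pairs. For a uniformly random
ranking, the expected total number of matchings retained by the frames
$(N,x)$, over all $x$, is at most $4(n-2d+4)$.}

\begin{proof}
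Let $J$ be the set of the $n-2d+4$ indices outside the support of $N$.
For $x\in S\subseteq J$, the probability that $B(N,x)=S\setminus\{x\}$
depends only on $|S|$, by symmetry. Call it $q_{|S|}$. For each fixed
$x$ these probabilities sum to one, so summing over $x$ gives
\[
\sum_{\emptyset\neq S\subseteq J}|S|\,q_{|S|}=|J|.
\]
When $B(N,x)=S\setminus\{x\}$, the number of matchings retained by
$(N,x)$ is the degree of $x$ in $\Gamma(N,S)$. This graph does not
depend on the ranking, and by~\eqref{eq:sparse} its degrees sum to at
most $4|S|$. The expected total is therefore
\[
\sum_{\emptyset\neq S\subseteq J}q_{|S|}\sum_{x\in S}
\deg_{\Gamma(N,S)}(x)\;\leq\;
4\sum_{\emptyset\neq S\subseteq J}|S|\,q_{|S|}\;=\;4|J|.\qedhere
\]
\end{proof}

\end{document}
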